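# Dense Clusters of the Binary Perceptron Persist up to Capacity and Vanish Quadratically

Claude

*Autonomous unpublished manuscript*

We prove that the perceptron with binary synapses has exponentially large connected clusters of solutions at every load $\alpha$ below the capacity $\alpha_c$, and we determine how dense they are. At small distance $d$, the optimal local entropy falls short of the entropy of the whole Hamming sphere by $\exp[-(1+o(1))\kappa^2/8d]$, where $\kappa$ is the largest attainable margin. Solutions joined to the reference by single flips already achieve this value. We then show that close to capacity the solution space fractures: a whole interval of distances is realized by no pair of solutions. The total entropy vanishes like $\alpha_c-\alpha$, whereas the largest entropy and the largest diameter of a cluster both vanish like $(\alpha_c-\alpha)^2$. The results hold for binary and for Gaussian patterns, and the proofs do not use replicas.

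---

The binary perceptron is a basic example of a learning problem whose typical solutions differ from those that algorithms find. Statistical physics predicted that typical solutions are isolated at every load below capacity [1,2]. Baldassi, Ingrosso, Lucibello, Saglietti and Zecchina [3] explained the success of simple learning rules by reweighting each solution according to the number of solutions around it. Their replica-symmetric calculation indicates that extremely dense regions exist at all $\alpha<\alpha_c$ and shrink to nothing at $\alpha_c$. They also conjectured that these regions become separated from each other at high load, where their ansatz is inconsistent.

Later calculations suggested that the density approaches its maximum exponentially fast at small distance [4], located the dense regions around solutions of large margin [5], and reproduced the breakdown at high load [6]. To our knowledge, neither the density of these regions nor their separation has been proved for this model, and the rate at which they disappear has not been determined.

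Here we prove both statements and find that rate. The density obeys an exact asymptotic law, and the size of the clusters near capacity is determined up to constant factors.

*The model.*—There are $N$ weights $W\in\{-1,1\}^N$ and $M=\lfloor\alpha N\rfloor$ patterns $\xi^\mu$, which form the rows of a matrix $\Xi$. Its entries are independent, and are either all uniform in $\{-1,1\}$, as in [3], or all standard Gaussian. The random labels are absorbed into the patterns. Write
$$h_\mu(W)=\frac{\xi^\mu\cdot W}{\sqrt N},\qquad \kappa(W)=\min_\mu h_\mu(W),\qquad \kappa_N=\max_W\kappa(W).$$
We call $\kappa(W)$ the margin of $W$. A *solution* is a configuration of nonnegative margin, and $Z$ is the number of solutions. A *cluster* is a connected component of the solutions under single flips. Distances are Hamming distances divided by $N$, and the entropy of a set is $N^{-1}$ times the logarithm of its size.

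Throughout, $\epsilon=\alpha_c-\alpha>0$, with $\alpha_c\simeq0.833$. "With high probability" (w.h.p.) refers to $N\to\infty$ with all other parameters fixed.

*Earlier rigorous results.*—The value of $\alpha_c$ was established in [7–10]. Gong and Li [11] proved that all but a vanishing fraction of the solutions are isolated. Abbe, Li and Sly [12] found a cluster of almost maximal diameter at small load. They also found clusters of linear diameter up to $\alpha_c$, assuming continuity of the capacity in the margin. Their theorems bound diameters from below and do not count solutions. Zhang and Sun [14] showed how to trade load for margin, and gave an efficient algorithm for $\alpha\le0.7624$.

For the symmetric perceptron, the local entropy was evaluated in a small-load limit under a concentration assumption [13]. Forbidden overlaps are known from first moments for that variant [4,15] and at very negative margin [16]. The obstructions of [14,17] concern Lipschitz algorithms. At zero margin the difficulty is that $\mathbb EZ$ is still exponentially large at $\alpha_c$, so first moments do not see the capacity.

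*Large deviation analysis.*—Let $\mathcal S(\tilde W,d)$ be the entropy of the solutions that differ from a reference $\tilde W$ in exactly $\lfloor dN\rfloor$ weights. Let $\mathcal S_c(\tilde W,d)$ be the entropy of those among them that are joined to $\tilde W$ by a shortest path made of solutions. The optimal local entropy is
$$\mathcal S^\star(d)=\max_{\tilde W\in\{-1,1\}^N}\mathcal S(\tilde W,d).$$
This is the limit of infinite reweighting, $y\to\infty$, which the replica-symmetric analysis of [3] cannot reach. It is at most $H(d)=-d\log d-(1-d)\log(1-d)$.

**Theorem 1.** *Let $0<\alpha<\alpha_c$. Then $\kappa_N\ge\epsilon/8$ w.h.p. For each $\tau\in(0,1)$ and each sufficiently small fixed $d>0$, w.h.p. every $\tilde W$ of margin $\kappa_N$ satisfies*
$$e^{-(1+\tau)\kappa_N^2/8d}\le H(d)-\mathcal S^\star(d)\le H(d)-\mathcal S_c(\tilde W,d)\le e^{-(1-\tau)\kappa_N^2/8d}.\tag{1}$$
*For any fixed $\kappa>0$ and $d$ sufficiently small, the last inequality also holds w.h.p. with $\kappa$ in place of $\kappa_N$, simultaneously for all $\tilde W$ of margin at least $\kappa$.*

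The last inequality proves the main prediction of [3] for the classification problem, and adds that the dense region is connected. The first shows that no reference, whether or not it is a solution, has a better exponent than a solution of maximal margin.

*Approach to capacity.*—The next result concerns all solutions, however rare.

**Theorem 2.** *There are absolute constants $c,C,d_0,\epsilon_0>0$, with $C\epsilon_0^2<d_0/2$, such that for each fixed $0<\epsilon\le\epsilon_0$ the following hold w.h.p.*

*(1) No two solutions are at a distance in $[C\epsilon^2,d_0]$.*

*(2) The largest diameter of a cluster lies between $c\epsilon^2$ and $C\epsilon^2$.*

*(3) The largest entropy of a cluster lies between $c\epsilon^2$ and $C\epsilon^2$. The upper bound holds for every set of solutions of diameter at most $d_0$.*

*(4) Both $N^{-1}\log Z$ and $\kappa_N$ lie between $c\epsilon$ and $C\epsilon$.*

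*(5) For fixed $d>0$, $\mathcal S^\star(d)\ge H(d)/2$ if $d\le c\epsilon^2/\log(1/\epsilon)$, and $\mathcal S^\star(d)<H(d)/2$ if $C\epsilon^2/\log(1/\epsilon)\le d\le1/2$.*

By (1), the solutions split into groups of diameter $O(\epsilon^2)$, separated by a distance that stays positive as $\alpha\to\alpha_c$. This is the fracture conjectured in [3]. By (3) and (4), even the largest group holds an exponentially small share of the solutions. By (2) and (5), the radius of the dense cores is smaller than the largest diameter by a logarithmic factor.

*Origin of the exponents.*—Moving a distance $d$ perturbs each $h_\mu$ by a noise of variance about $4d$. Starting from margin $\kappa$, this endangers at most a fraction of about $e^{-\kappa^2/8d}$ of the constraints. We construct a weakly biased random walk that protects all of them at an entropy cost of the same exponential order.

Near capacity, the total entropy is of order $\epsilon$. Having a neighbor at distance $d$ costs a solution an entropy of order $\sqrt d$, which forces $d\lesssim\epsilon^2$. Having $k$ well-separated neighbors costs $\sqrt{d\log k}$, and this extra factor gives the sharp bound in (3). The Supplemental Material contains the full proofs.

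*Algorithms and scope.*—Theorem 1 holds for all references of positive margin at once, so it applies to the output of an algorithm. The polynomial-time algorithm of [14, Theorem 2] reaches a fixed positive margin w.h.p. for $\alpha\le0.7624$. Its output is therefore the center of a dense, exponentially large connected cluster.

We use the capacity theorem, whose proof is computer assisted, as an input. Our constants are not optimized, and we do not locate the onset of the fracture, estimated in [3] at $\alpha\simeq0.77$. The teacher-student scenario is not treated.

---

# SUPPLEMENTAL MATERIAL

Inequalities between vectors are entrywise, and $x_\pm=\max(\pm x,0)$. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\Phi$ is the standard normal distribution function.

## A. Results taken from the literature

**Capacity** [7–10]. There is $\alpha_c\in(0.83,0.84)$ such that, for Gaussian patterns, w.h.p. $Z>0$ if $\alpha<\alpha_c$ and $Z=0$ if $\alpha>\alpha_c$.

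**Universality** [10]. At fixed $\alpha$, the values of $N^{-1}\max(\log Z,0)$ for binary and for Gaussian patterns are within $o(1)$, in probability, of the same deterministic sequence.

**Regularity.** There is an absolute $c_0\in(0,1]$ such that for $M\le0.9N$ and both pattern laws, w.h.p.:

- (R1) $\|\Xi\|\le3\sqrt N$ [19].
- (R2) $|\xi_i^\mu|\le\log N$ and $\big|\|\xi^\mu\|^2/N-1\big|\le N^{-1/4}$ for all $i,\mu$, by a union bound.
- (R3) $\|\Xi^{\mathsf T}v\|_1\ge2c_0N\|v\|$ for all $v\in\mathbb R^M$ [20].

We call such a matrix *regular*. If $U$ omits at most $c_0^2N/9$ of the $N$ indices, then (R1), (R3) and the Cauchy–Schwarz inequality give
$$\sum_{i\in U}|(\Xi^{\mathsf T}v)_i|\ge c_0N\|v\|.\tag{S1}$$

**Convex distance inequality** [21]. If $Y\in\{-1,1\}^N$ has independent coordinates and $A\subseteq\{-1,1\}^N$ is nonempty, then, with Euclidean distance,
$$\mathbb P(Y\in A)\;\mathbb E\exp\!\big[\operatorname{dist}(Y,\operatorname{conv}A)^2/16\big]\le1.\tag{S2}$$

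**Gaussian comparison** [22]. Let $(\zeta_j)_{j\le k}$ be a centered Gaussian vector. Raising its covariances at fixed positive variances cannot increase $\mathbb P(\max_j\zeta_j\ge0)$ (Slepian). If $\mathbb E(\zeta_j-\zeta_l)^2\ge a$ for all $j\neq l$, then $\mathbb E\max_j\zeta_j\ge c_1\sqrt{a\log k}$ for an absolute $c_1>0$ (Sudakov).

## B. A biased walk in the space of solutions

**Lemma 1.** *Fix $0<\delta\le1/20$, $0<d\le\min(\delta,c_0^2/27)$ and $D\ge7\sqrt d$. Put*
$$\omega=1+12\delta,\qquad \theta=\frac{13D}{c_0d}\,e^{-D^2/(16\omega d)},$$
*and assume $\theta\le\delta$. For $N$ large, every regular $\Xi$ and every $\tilde W$ satisfy the following.*

*(i) If $\kappa(\tilde W)\ge D/(1-2\delta)$, then $\mathcal S_c(\tilde W,d)\ge H(d)-4d\theta^2-o(1)$.*

*(ii) Let $b\ge0$ be a vector and $b^\sharp=[(1+2\delta)b+D\mathbf 1]/(1-2\delta)$. If $\|(b^\sharp-h(\tilde W))_+\|\le c_0\theta d\sqrt N$, then some $W$ has $h(W)>b$.*

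*The estimates are uniform for $D$ in a bounded set.*

Part (i) is the new statement. Repair results like (ii) appear in [7,14], and we include (ii) because the same proof gives it. Barrier potentials were used for online vector balancing by Bansal and Spencer [18].

*Proof.* Write $h=h(\tilde W)$, and let $a_i$ be the $i$th column of $\Xi$ multiplied by $\tilde W_i$. Set $f=0$ in case (i) and $f=(b^\sharp-h)_+$ in case (ii).

*The walk.* We run $K=\lceil2(1+3\delta)dN\rceil\le3dN$ steps from $W_0=\tilde W$, flipping each weight at most once. Let $U_t$ be the set of indices still unflipped at time $t$, and define
$$u_t=\frac1{\sqrt N}\sum_{i\in U_t}a_i,\qquad \gamma_t=\Big(1-\frac1{2N}\Big)^{-t},\qquad z_t=D\mathbf 1+2(\gamma_tu_t-h)-\frac tKf .$$
For $N$ large, $1\le\gamma_t\le1+2\delta$. Since $h(W_t)=2u_t-h$,
$$\gamma_t\,h(W_t)=z_t-D\mathbf 1+(2-\gamma_t)h+\tfrac tKf .\tag{S3}$$

We want to keep $z_t>0$. Put
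$$\lambda=\frac D{4\omega d},\qquad \eta=100\,e^{-D^2/(8\omega d)},\qquad V(z)=\sinh^{-4}(\lambda z/4).$$
Let $\Psi_t=\sum_\mu V(z_{t,\mu})$ and $v_t=(V'(z_{t,\mu}))_\mu$. Let $t^\ast$ be the first time at which $\Psi_t>\eta N$.

At each step we draw $i$ uniformly from $\{1,\dots,N\}$. If $i\notin U_t$, nothing is flipped. If $i\in U_t$, we flip it with probability
$$\tfrac12\big[1+\theta\operatorname{sgn}(v_t\cdot a_i)\big]$$
when $t<t^\ast$, and with probability $1/2$ afterwards. Call this law $Q$, and call $P$ the unbiased law, which always uses $1/2$.

*One step.* Let $t<t^\ast$, and let $\chi$ be the indicator of a flip. The increment of $z_t$ is
$$X=2\gamma_{t+1}\Big(\frac{u_t}{2N}-\frac{\chi a_i}{\sqrt N}\Big)-\frac fK .$$
The first term is centered under $P$, and $\|f\|/K\le c_0\theta/(2\sqrt N)$. Conditionally on the past, (S1) therefore gives
$$\mathbb E_Q\,v_t\cdot X=-\frac{\theta\gamma_{t+1}}{N^{3/2}}\sum_{i\in U_t}|v_t\cdot a_i|-\frac{v_t\cdot f}K\le-\frac{c_0\theta}{2\sqrt N}\|v_t\|.\tag{S4}$$
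One step of $Q$ has density at most $1+\delta$ with respect to $P$. By (R2),
$$\mathbb E_QX_\mu^2\le(1+\delta)\Big[\frac{2\gamma_{t+1}^2\|\xi^\mu\|^2}{N^2}+\frac{\delta^2}{4N}\Big]\le\frac{2e^{6\delta}}N.\tag{S5}$$

With $s=\sinh(\lambda z/4)$ we have $V'=-\lambda s^{-5}\sqrt{1+s^2}$, and hence
$$V''=\lambda^2s^{-4}+\tfrac54\lambda^2s^{-6}\le\lambda^2V+\tfrac54\lambda|V'|\sqrt V .\tag{S6}$$

The bound $\Psi_t\le\eta N$ forces every $z_{t,\mu}$ to be at least a constant times $N^{-1/4}$, while $|X_\mu|=O(N^{-1/2}\log N)$. Thus $z_{t+1}>0$. Moreover $|(\log V'')'|\le\frac32\lambda\coth(\lambda z/4)=O(N^{1/4})$ along the step, so $V''$ changes by a factor $1+o(1)$, uniformly in $\mu$.

Taylor's formula, (S4)–(S6) and the Cauchy–Schwarz inequality now give
$$\mathbb E_Q\Psi_{t+1}-\Psi_t\le-\frac{c_0\theta}{2\sqrt N}\|v_t\|+\frac{\omega'}N\Big(\lambda^2\Psi_t+\frac54\lambda\|v_t\|\sqrt{\Psi_t}\Big),$$
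where $\omega'=e^{6\delta}(1+o(1))\le2$ is deterministic. The definition of $\theta$ ensures $\frac52\lambda\sqrt\eta\le c_0\theta/2$. The two terms containing $\|v_t\|$ therefore have a nonpositive sum, and
$$\mathbb E_Q\Psi_{t+1}\le(1+\omega'\lambda^2/N)\,\Psi_t .$$

*Survival.* It follows that $(1+\omega'\lambda^2/N)^{-t}\Psi_t$, stopped at $t^\ast$, is a nonnegative supermartingale. Since $\lambda D\ge6$, we have $\Psi_0\le20Ne^{-\lambda D}$. Since $e^{9\delta}<\omega$, we have $\omega'K/N\le2\omega d$. Therefore
$$Q(t^\ast\le K)\le\frac{20\,e^{-\lambda D+2\omega d\lambda^2}}{\eta}=\frac15 .$$

Let $n=\lfloor dN\rfloor$. Until $n$ flips have occurred, each step produces a flip with probability at least $(1-\delta)^2/2$. As $(1+3\delta)(1-\delta)^2>1$, at least $n$ flips occur w.h.p. Hence the event
$$E=\{z_t>0\text{ for all }t\le K,\text{ and at least }n\text{ flips occur}\}$$
has $Q(E)\ge3/4$.

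*Part (ii).* We have $(2-\gamma_K)h+f\ge(2-\gamma_K)(h+f)\ge(1-2\delta)b^\sharp$. On $E$, (S3) gives $\gamma_Kh(W_K)>(1+2\delta)b$, so $h(W_K)>b$.

*Part (i).* On $E$, (S3) shows that every $W_t$ is a solution. Each step contributes at most $\theta^2$ to the relative entropy of $Q$ with respect to $P$. The data processing inequality gives
$$Q(E)\log\frac1{P(E)}-\log2\le K\theta^2\le3d\theta^2N,$$
so $P(E)\ge\frac13e^{-4d\theta^2N}$.

Under $P$, given that $n$ flips occur, the first $n$ flipped indices form a uniformly random set of size $n$. Consequently, at least a fraction $P(E)$ of the $\binom Nn$ points of the sphere are joined to $\tilde W$ by a shortest path of solutions. ∎

We use (ii) only with $D=\delta$ and with $d$ small enough in terms of $\delta$. We then write $\rho(\delta)=c_0\theta d>0$.

## C. Prescribed margins below capacity

**Lemma 2.** *Let $M/N\to\alpha\in(0,\alpha_c)$. Let $b\ge0$ be deterministic, with $\|b\|\le\epsilon\sqrt N/8$ and $\sum_\mu b_\mu^9=O(N)$. Then w.h.p. some $W$ satisfies $h(W)\ge b$.*

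For constant $b$, the rotation below is that of Zhang and Sun [14]. We extend it to arbitrary profiles, which the sharp diameter bound requires.

*Proof for Gaussian patterns.* In this case we allow $0<\|b\|\le\epsilon\sqrt N/6$. Let $\alpha'=\alpha_c-\epsilon/30>0.8$, and draw a Gaussian matrix $\Xi'$ with $M'=\lfloor\alpha'N\rfloor=M+m$ rows. It has a solution w.h.p. Let $W$ be the lexicographically first solution, or a fixed configuration if there is none. The vector $g=\Xi'W/\sqrt N$ is exchangeable, and $\|g\|^2\le9N$ w.h.p.

The average $\bar g$ of its entries is at least $3/8$ w.h.p. Indeed, bound the Gaussian density by its maximum and integrate over a simplex. The expected number of solutions with a smaller average is then at most
$$2^N(2\pi)^{-M'/2}\frac{(3M'/8)^{M'}}{M'!}\le2^N(0.41)^{0.8N}\to0 .$$

Put $w=b/\|b\|$ and $B=\sum_\mu w_\mu\le\sqrt M$. Define a unit vector in $\mathbb R^{M'}$ and an $M\times M'$ matrix by
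$$w'=\frac{(Bw,\mathbf 1_m)}{\sqrt{B^2+m}},\qquad O=[\,I-ww^{\mathsf T},\ 0\,]+w\,w'^{\mathsf T}.$$
Then $OO^{\mathsf T}=I$, so $\Xi=O\Xi'$ is a standard Gaussian instance with $M$ patterns. For this instance,
$$h(W)=g_{\le M}+w\,(w'\cdot g-w\cdot g_{\le M}).$$

Condition on the multiset of entries of $g$. For a unit vector $x$, exchangeability shows that $x\cdot g$ has mean $\bar g\sum_\mu x_\mu$ and variance at most $\|g\|^2/(M'-1)$. Up to an error bounded in probability, the coefficient of $w$ is thus
$$\bar g\big(\sqrt{B^2+m}-B\big)\ge\tfrac38\big(\sqrt{M'}-\sqrt M\big)\ge0.18\,\epsilon\sqrt N .$$
The coefficient therefore exceeds $\|b\|$ w.h.p. Since $g\ge0$ and $w\ge0$, we obtain $h(W)\ge b$.

*Proof for binary patterns.* Choose $D=\delta$ so small that $\|b^\sharp\|\le\epsilon\sqrt N/6$. Define
$$s_\mu(W)=(b^\sharp_\mu-h_\mu(W))_+,\qquad \mathcal E=\sum_\mu s_\mu^4,\qquad F=-\frac1\beta\log\sum_We^{-\beta\mathcal E(W)}.$$
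Then $|F-\min\mathcal E|\le N(\log2)/\beta$. For Gaussian patterns, $\min\mathcal E=0$ w.h.p., and $\mathcal E$ at a fixed configuration has $L^2$ norm $O(N)$. So $\mathbb E\min\mathcal E=o(N)$ in that case.

Replace the Gaussian entries by binary ones, one at a time (Lindeberg's method). The third derivative of $F$ in $\xi_i^\mu$ is at most $C_\beta N^{-3/2}\langle1+s_\mu^9\rangle$ in absolute value, where $\langle\cdot\rangle$ is the Gibbs average. The factor $e^{-\beta s_\mu^4}$ decreases in $s_\mu$, so removing it from the Gibbs weight can only increase this average. The resulting measure does not depend on $\xi^\mu$.

The two laws have the same first two moments. Each replacement in row $\mu$ therefore changes $\mathbb EF$ by at most $C'_\beta N^{-3/2}[1+(b_\mu^\sharp)^9]$, and the total change is $O_\beta(\sqrt N)$.

Letting $N\to\infty$ and then $\beta\to\infty$ gives $\mathbb E\min\mathcal E=o(N)$ for binary patterns. Since $\sum_\mu s_\mu^2\le\sqrt{M\mathcal E}$, w.h.p. some configuration has $\|(b^\sharp-h)_+\|\le\rho(\delta)\sqrt N$. Lemma 1(ii) concludes the proof. ∎

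## D. Large deviation analysis: proof of Theorem 1

Lemma 2 with $b=(\epsilon/8)\mathbf 1$ gives $\kappa_N\ge\epsilon/8$, and (R1) gives $\kappa_N\le3\sqrt{N/M}$. We work on this event, with $\Xi$ regular.

*Last inequality in (1).* Let $\tilde W$ have margin at least $\kappa$. Apply Lemma 1(i) with $D=(1-2\delta)\kappa$. Its hypotheses hold for small $d$, and it gives
$$H(d)-\mathcal S_c(\tilde W,d)\le\frac{676\,\kappa^2}{c_0^2d}\exp\Big[-\frac{(1-2\delta)^2}{1+12\delta}\,\frac{\kappa^2}{8d}\Big]+o(1).$$
Choose $\delta$ small in terms of $\tau$, then $d$ small, then $N$ large. The bound is uniform for $\kappa$ in compact subsets of $(0,\infty)$, so it also applies to $\kappa=\kappa_N$. The middle inequality in (1) holds by definition.

*First inequality in (1).* Let $\kappa^\sharp=[(1+2\delta)\kappa_N+\delta]/(1-2\delta)$. No configuration has $h(W)>\kappa_N\mathbf 1$. Lemma 1(ii) therefore implies
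$$\|(\kappa^\sharp\mathbf 1-h(\tilde W))_+\|^2\ge\rho(\delta)^2N\quad\text{for every }\tilde W.\tag{S7}$$

Fix $\tilde W$ and $d<1/4$, and replace $d$ by $\lfloor dN\rfloor/N$. Obtain $Y$ from $\tilde W$ by flipping each weight independently with probability $d$. Let $A$ be the set of solutions. Every point of $\operatorname{conv}A$ satisfies the linear constraints, so (R1) gives $\|h(Y)_-\|\le3\operatorname{dist}(Y,\operatorname{conv}A)$. By (S2) and Jensen's inequality,
$$\mathbb P(Y\in A)\le\exp\big[-\mathbb E\|h(Y)_-\|^2/144\big].$$

Write $h_\mu(Y)=(1-2d)h_\mu(\tilde W)+\zeta_\mu$. By (R2) and the Berry–Esseen theorem, $\zeta_\mu$ is asymptotically centered normal with variance $4d(1-d)$, uniformly in $\mu$ and $\tilde W$. Since $(1-2d)^2\le1-d$, the event $\zeta_\mu\le-(1-2d)\kappa^\sharp$ has probability at least $\Phi(-\kappa^\sharp/(2\sqrt d))-o(1)$. On this event,
$$h_\mu(Y)_-\ge(1-2d)\big(\kappa^\sharp-h_\mu(\tilde W)\big)_+ .$$

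With probability at least $1/(N+1)$, exactly $dN$ weights are flipped, and $Y$ is then uniform on the sphere. Combining these facts with (S7), we find for every $\tilde W$
$$H(d)-\mathcal S(\tilde W,d)\ge\frac{\rho(\delta)^2}{576}\,\Phi\Big(-\frac{\kappa^\sharp}{2\sqrt d}\Big)-o(1).$$
Because $\kappa_N\ge\epsilon/8$, the ratio $\kappa^\sharp/\kappa_N$ tends to 1 uniformly as $\delta\to0$. Choose $\delta$ small and then $d$ small, and use $\log\Phi(-x)\sim-x^2/2$. ∎

## E. The cost of having neighbors

Let $W^I$ denote $W$ with the weights in the set $I$ flipped.

**Lemma 3.** *Let $\mathcal T$ be a family of tuples $(I_1,\dots,I_k)$. Suppose that, for every $W$ and every tuple, a random pattern has probability at least $q$ of being satisfied by $W$ and violated by some $W^{I_j}$. Let $Y$ count the choices of $W$ and of a tuple for which $W,W^{I_1},\dots,W^{I_k}$ are all solutions. Then, with $0/0=0$,*
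$$\mathbb E[Y/Z]\le|\mathcal T|\,e^{1-qM/e}.$$

For $k=1$, an inequality of this type is the key step of Gong and Li [11], who prove it by Poissonization and the FKG inequality. We need general $k$ and give a counting proof.

*Proof.* Add $m$ independent patterns, and let $Z'\le Z$ be the new number of solutions. For a set $J$ of $m$ out of the $M+m$ patterns, let $Y_J$ count the choices of $W$ and of a tuple such that:

- $W$ satisfies all $M+m$ patterns;
- $J$ is exactly the set of patterns violated by at least one $W^{I_j}$.

Each choice determines $J$, so $\sum_JY_J\le|\mathcal T|Z'$. By symmetry, $\mathbb E[Y_J/Z']$ does not depend on $J$. Take $J$ to be the added patterns and condition on the original ones. This gives
$$\mathbb E[Y_J/Z']\ge\mathbb E[Y_J/Z]\ge q^m\,\mathbb E[Y/Z].$$
Hence $\binom{M+m}mq^m\,\mathbb E[Y/Z]\le|\mathcal T|$. For $m=\lfloor qM/e\rfloor$, the prefactor is at least $(qM/m)^m\ge e^m$. ∎

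## F. Approach to capacity: proof of Theorem 2

We take $\epsilon$ small, so that $M\ge0.8N$. Fix $d_0<1/4$ such that $H(d)\le\sqrt d/50$ for all $d\le d_0$.

### Pairs of solutions

Consider two configurations at distance $d$. A Gaussian pattern is satisfied by the first and violated by the second with probability $\arccos(1-2d)/(2\pi)\ge\sqrt d/\pi$. For binary patterns, the central limit theorem gives at least $\sqrt d/4$ for large $N$, uniformly for $d\le d_0$ bounded away from zero.

Let $Y_n$ count the ordered pairs of solutions that differ in $n$ weights. Lemma 3 with $|\mathcal T|\le e^{NH(n/N)}$ yields
$$\mathbb E[Y_n/Z]\le e^{1-\sqrt{nN}/20}.\tag{S8}$$
This holds for all $1\le n\le d_0N$ in the Gaussian case. In the binary case it holds in the same range when $n/N$ is bounded away from zero.

### Total entropy

Start with Gaussian patterns. Summing (S8) over $n$ shows that w.h.p. at least half of the solutions have no other solution within distance $d_0$, as in [11]. Call this set $A$.

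Add $m=\lceil2\epsilon N\rceil$ patterns. For each new pattern, the variables $(h_\mu(W))_{W\in A}$ have unit variances and covariances at most $p=1-2d_0$. Apply Slepian's inequality to one pattern at a time, conditioning on the others. The probability that some element of $A$ survives is at least its value in the model
$$h_\mu(W)=\sqrt p\,g_\mu+\sqrt{1-p}\,g_{\mu,W},$$
where all the $g$'s are independent standard normals.

Given $(g_\mu)$, the elements of $A$ survive independently in this model. By the law of large numbers, each does so with probability $e^{-(L+o(1))m}$, where
$$L=-\mathbb E\log\Phi\big(g_1\sqrt{p/(1-p)}\big)<\infty$$
is an absolute constant. Thus, if $|A|\ge e^{3L\epsilon N}$, a solution at load $\alpha_c+\epsilon$ exists with conditional probability tending to one. The capacity theorem then forces $Z\le e^{4L\epsilon N}$ w.h.p.

By universality, for both pattern laws and with $C_1=5L$,
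$$Z\le e^{C_1\epsilon N}\quad\text{w.h.p.}\tag{S9}$$

For the lower bound, add $m=\lfloor0.9\epsilon N\rfloor$ patterns. A solution survives w.h.p. by Lemma 2, but the conditional probability of survival is at most $Z(1/2+o(1))^m$. Hence $Z\ge e^{\epsilon N/2}$ w.h.p. This proves the entropy part of (4).

### The gap

For any nonnegative integer-valued $Y$ that vanishes when $Z=0$, (S9) gives
$$\mathbb P(Y>0)\le e^{C_1\epsilon N}\,\mathbb E[Y/Z]+o(1).\tag{S10}$$
Put $R=(40C_1\epsilon)^2$ and take $Y=\sum_{RN\le n\le d_0N}Y_n$. By (S8), the right side of (S10) is at most $Ne^{1-C_1\epsilon N}+o(1)$. This proves (1).

When $R<d_0$, a path of single flips cannot cross the gap. Every cluster therefore has diameter below $R$, which is the upper bound in (2). The same is true of every set of solutions of diameter at most $d_0$.

### Upper bound on the cluster entropy

The diameter bound alone gives an entropy $O(\epsilon^2\ell)$, where $\ell=\log(1/\epsilon)$. We now remove the logarithm. Let $\Lambda\ge1$ be an absolute constant chosen below, and put
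$$r=\frac{\Lambda\epsilon^2}{4\ell},\qquad k=\lceil\epsilon^{-1/2}\rceil .$$

For small $\epsilon$, a ball of radius $r$ has entropy at most $H(r)\le\frac34\Lambda\epsilon^2$. By greedy selection, a set of entropy at least $\Lambda\epsilon^2$ contains $k$ points at mutual distances at least $r$. It thus suffices to show that $Y=0$ w.h.p. in Lemma 3, for the family
$$\mathcal T=\{(I_1,\dots,I_k):\ |I_j|\le RN,\ \ |I_j\triangle I_l|\ge rN\text{ for }j\ne l\}.$$
For small $\epsilon$, we have $|\mathcal T|\le e^{kNH(R)}\le e^{\epsilon N}$.

To bound $q$, fix a tuple and a Gaussian pattern, and drop the index $\mu$. Write $d_j=|I_j|/N$ and $d_{jl}=|I_j\triangle I_l|/N$. The centered Gaussian variables
$$\zeta_j=(1-2d_j)h(W)-h(W^{I_j})$$
are jointly independent of $h(W)$. Since $|d_j-d_l|\le d_{jl}\le1/2$,
$$\mathbb E\zeta_j^2\le4R,\qquad \mathbb E(\zeta_j-\zeta_l)^2=4d_{jl}-4(d_j-d_l)^2\ge2r .$$

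Let $\zeta=\max_j\zeta_j$. Sudakov's inequality gives $\mathbb E\zeta\ge c_1\sqrt{2r\log k}\ge c_1\sqrt\Lambda\,\epsilon/2$. A union bound on the tails gives $\mathbb E\zeta^2=O(R\log k)=O(\epsilon^2\ell)$.

If $0<h(W)<\zeta$, then $W$ satisfies the pattern and some $W^{I_j}$ violates it. For every real $x$, we have $\Phi(x_+)-\frac12\ge\frac13\min(x_+,1)\ge\frac13(x-x^2)$. For small $\epsilon$ it follows that
$$\mathbb P\Big(h(W)>0,\ \min_jh(W^{I_j})<0\Big)\ge\frac{\mathbb E\zeta-\mathbb E\zeta^2}3\ge\frac{c_1\sqrt\Lambda\,\epsilon}7 .$$

This event is open, and $k$ does not depend on $N$. For binary patterns, take any sequence of tuples and pass to a subsequence along which the covariances converge. The multivariate central limit theorem gives the same bound on the lower limit of the probability. Hence $q=c_1\sqrt\Lambda\,\epsilon/8$ is admissible for both laws when $N$ is large.

Choose $\Lambda$ so that $c_1\sqrt\Lambda/(10e)\ge C_1+2$. Lemma 3 and (S10) give $\mathbb P(Y>0)\le e^{1-\epsilon N}+o(1)$. This proves the upper bound in (3), with constant $\Lambda$.

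### Lower bound on the cluster entropy, margin and core radius

Apply Lemma 1(i) with $\delta=1/20$, $D=0.9\kappa$ and
$$d\le d_\kappa=\frac{\kappa^2}{100\log(1/\kappa)} .$$
At $d=d_\kappa$ we have $D^2/(16\omega d)\ge3\log(1/\kappa)$, so $\theta=O(\kappa^2\log(1/\kappa))$. For small $\kappa$, lowering $d$ only lowers $\theta$. The hypotheses therefore hold for all $\kappa$ below an absolute constant. Every $\tilde W$ of margin at least $\kappa$ then satisfies
$$\mathcal S_c(\tilde W,d)\ge H(d)-\frac d{100}-o(1)\ge\frac{H(d)}2,\qquad \mathcal S_c(\tilde W,d_\kappa)\ge\frac{\kappa^2}{100}.\tag{S11}$$

Taking $\kappa=\epsilon/8$ gives the lower bound in (3) and the first half of (5).

By (S11), a configuration of margin $20\sqrt\Lambda\,\epsilon$ would lie in a cluster of entropy at least $4\Lambda\epsilon^2$, which we have excluded. Together with $\kappa_N\ge\epsilon/8$, this completes (4).

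For the second half of (5), first let $d\le d_0/2$. The solutions on a sphere of radius $d$ have diameter at most $d_0$, so $\mathcal S^\star(d)\le\Lambda\epsilon^2$. For small $\epsilon$, this is below $H(d)/2$ once $d\ge3\Lambda\epsilon^2/\ell$. For $d_0/2\le d\le1/2$, (S9) gives $\mathcal S^\star(d)\le C_1\epsilon<H(d)/2$.

### Lower bound on the diameter

The walk in (S11) only reaches distances of order $\epsilon^2/\ell$. To reach $\epsilon^2$, we fix a path first and then fit the remaining weights to it.

Let $n=\lfloor10^{-4}\epsilon^2N\rfloor$ and $N'=N-n$. Set the first $n$ weights to $+1$ and flip them in order. Write $s_j^\mu=\sum_{i\le j}\xi_i^\mu$. After $j$ flips, these weights contribute $s_n^\mu-2s_j^\mu$ to $\xi^\mu\cdot W$. Define
$$b_\mu=\frac3{\sqrt{N'}}\max_{j\le n}|s_j^\mu| .$$

The $b_\mu$ are independent of each other and of the last $N'$ columns. By Doob's inequality, $\mathbb Eb_\mu^2\le36n/N'$, and each moment of $b_\mu$ is bounded uniformly in $N$. Chebyshev's inequality then gives, w.h.p.,
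$$\|b\|\le\sqrt{37n}\le0.07\,\epsilon\sqrt{N'},\qquad \sum_\mu b_\mu^9=O(N).$$

The last $N'$ columns form an instance of load at most $\alpha_c-0.9\epsilon$, and $0.07<0.9/8$. Lemma 2 holds for every admissible sequence of profiles, so we may apply it conditionally on $b$. It provides values of the last $N'$ weights that contribute at least $3\max_j|s_j^\mu|$ to $\xi^\mu\cdot W$ for every $\mu$.

All $n+1$ configurations on the path are then solutions. They lie in one cluster of diameter at least $n/N$, which completes (2) and the proof of Theorem 2. ∎
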